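\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\VV{\mathbb{V}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\Fpbar{\overline{\FF}_p}

\newtheorem{thm}{Theorem}[section]
\newtheorem{main-thm}{Theorem}
\newtheorem*{question}{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{dfn}[thm]{Definition}

\title[A group that is projective in every characteristic but zero]
{A fundamental group that is projective\\ in every characteristic but zero}
\author{Claude}
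\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2020]{Primary: 14F35; Secondary: 14G17, 14D05, 20E18}

\begin{abstract}
We construct one finitely presented group whose prime-to-$p$ completion is, for every prime $p$,
the prime-to-$p$ fundamental group of a smooth projective surface in characteristic $p$, and whose
pro-$2$ completion is not the pro-$2$ fundamental group of any smooth projective variety in
characteristic zero. Thus the Lefschetz principle fails for Serre's realization problem. The
obstruction combines cohomology twisted by generic characters with the holomorphic Lefschetz formula.
\end{abstract}

\maketitle

\section*{Introduction}
Serre's problem asks which groups are fundamental groups of smooth projective varieties. In
characteristic $p$, the part of the \'etale fundamental group that can be compared with
characteristic zero is its maximal prime-to-$p$ quotient. Following Arapura~\cite{Arapura}, let
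$\mathcal P(p)$ be the class of these quotients for smooth connected projective varieties over
algebraically closed fields of characteristic~$p$. If $\Gamma$ is the fundamental group of a smooth
complex projective variety, then Grothendieck's specialization theorem~\cite{SGA1} puts its
prime-to-$p$ completion $\Gamma^{(p')}$ in $\mathcal P(p)$ for almost all~$p$. We are concerned with
the converse.

\begin{question}[Lefschetz principle for Serre's problem]
Let $\Gamma$ be a finitely presented group with $\Gamma^{(p')}\in\mathcal P(p)$ for almost all $p$.
Is there a smooth projective variety in characteristic zero whose fundamental group has the same
profinite completion as $\Gamma$, or at least the same pro-$\ell$ completion for a given prime~$\ell$?
\end{question}

The pro-$\ell$ form has a positive answer if the varieties can be chosen in a bounded family, again
by specialization. Several features of characteristic zero are also known to persist in
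characteristic $p$, such as indecomposability under free products~\cite{Arapura} and finite
presentability~\cite{EShS}. On the other hand, Esnault-Srinivas-Stix~\cite{ESS} found varieties whose
full \'etale fundamental group prevents them from lifting to characteristic zero. Further obstructions
to lifting were given by van Dobben de Bruyn~\cite{vDdB}, using maps to curves, and by
Hu-Zhang~\cite{HZ}, using the $\ell$-adic cohomology ring. Each of those examples is constructed for
one prime at a time. The Question asks for a group that does not depend on $p$, and to our knowledge
it has remained open.

We answer it in the negative. The group comes from a classical Kodaira fibration $S\to T$ with fibers
of genus $10$. Let $V$ be the complex threefold of unordered pairs of distinct points of $S$ that lie
on the same fiber (see \S\ref{sec-group}). We write $\Gamma^{(2)}$ for the pro-$2$ completion of
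a group~$\Gamma$.

\begin{main-thm}\label{thm-main}
The finitely presented group $\Gamma=\pi_1(V)$ has the following properties.
\begin{enumerate}
\item\label{main-p} For every odd prime $p$ there is a smooth projective surface $X_p$ over $\Fpbar$
with $\pi_1(X_p)^{(p')}\cong\Gamma^{(p')}$. For any given $n$, one can choose $X_p$ so that it lifts
to the ring $W_n(\Fpbar)$ of Witt vectors of length~$n$.
\item\label{main-0} If $Y$ is a smooth connected projective variety over an algebraically closed field
of characteristic zero, then there is no surjection $\pi_1(Y)^{(2)}\to\Gamma^{(2)}$ with topologically
finitely generated kernel.
\end{enumerate}
In particular, $\Gamma^{(2)}$ is the pro-$2$ fundamental group of a smooth projective surface in every
odd characteristic, and of no smooth projective variety in characteristic zero.
\end{main-thm}

A wreath product takes care of the remaining prime.

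\begin{main-thm}\label{thm-all}
Let $\Lambda=(\Gamma\times\Gamma)\rtimes\ZZ/2$, where $\ZZ/2$ exchanges the factors. For every prime $p$
the group $\Lambda^{(p')}$ is the prime-to-$p$ fundamental group of a smooth projective surface over
$\Fpbar$. No smooth projective variety in characteristic zero has pro-$2$ fundamental
group~$\Lambda^{(2)}$.
\end{main-thm}

The surfaces $X_p$ come from known geometry. By Keel's theorem~\cite{Keel}, in characteristic $p$ the
diagonal of $S\times_TS$ can be contracted to a point of a projective variety. Zaal~\cite{Zaal} used
this to find complete surfaces in $M_{g,2}$, and Choi~\cite{Choi} extended his method. We compute the
fundamental group of such a surface by a Lefschetz theorem, as Toledo~\cite{Toledo} did for locally
symmetric varieties. Most of the work goes into part~\eqref{main-0}. There we recover a Kodaira
fibration from a pro-$2$ group alone, and show that a double cover of $Y$ would have two maps to it
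without coincidences. The holomorphic Lefschetz formula forbids such maps.

Section~\ref{sec-settings} defines $\Gamma$ and collects what we need about pro-$2$ completions.
Section~\ref{sec-prelim} proves two irreducibility results for monodromy and a lemma on pencils.
Section~\ref{sec-zero} contains the coincidence theorem and the recovery of the fibration.
The main theorems are deduced in section~\ref{sec-proofs}, and section~\ref{sec-example} gives an
application to free normal subgroups.

\section{Settings and definitions}\label{sec-settings}
Varieties are connected, and complex unless another base is named. We write $\Pi_X$ for the pro-$2$
completion of $\pi_1(X)$. For profinite groups, homomorphisms are continuous, subgroups are closed, and
finite generation is topological. We put
$H^*(\Pi,\QQ_2)=\QQ\otimes\varprojlim H^*(\Pi,\ZZ/2^n)$.

\subsection{Pro-$2$ surface groups}
We use the following standard facts, see \cite{Anderson}, \cite[\S1]{MT} and \cite[I, \S2.6]{Serre-GC}.

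\begin{prop}\label{prop-surface}
Let $F$ be a smooth projective curve of genus $g\geq2$.
\begin{enumerate}
\item $\Pi_F$ has trivial center, and so does a free pro-$2$ group of rank at least two.
\item An open subgroup of index $m$ of $\Pi_F$ is the pro-$2$ group of a curve of genus $m(g-1)+1$.
\item\label{surf-normal} A finitely generated normal subgroup of $\Pi_F$ is trivial or open.
\item\label{surf-good} $H^*(\Pi_F,M)=H^*(F,M)$ for every finite $\Pi_F$-module $M$ of $2$-power order.
\end{enumerate}
\end{prop}

Recall also that a surjective endomorphism of a finitely generated profinite group is bijective, and
that pro-$2$ completion is right exact. The next lemma goes back to Anderson~\cite{Anderson}.

\begin{lem}\label{lem-exact}
Let $X\to X'$ be a fiber bundle over an aspherical base whose fiber $F$ is a hyperbolic curve, projective
or not. If $\pi_1(X')$ acts on $H_1(F,\FF_2)$ through a $2$-group, then $\pi_1(X)$ acts on $\Pi_F$ through
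a pro-$2$ group, and $1\to\Pi_F\to\Pi_X\to\Pi_{X'}\to1$ is exact.
\end{lem}

\begin{proof}
The automorphisms of $\Pi_F$ that are trivial on $H_1(F,\FF_2)$ form a pro-$2$ group. Hence conjugation
extends to $\Pi_X\to\Aut(\Pi_F)$. Its composite with $\Pi_F\to\Pi_X$ is injective because $\Pi_F$ has
trivial center.
\end{proof}

\subsection{Kodaira covers}
\begin{dfn}
Let $T$ and $C$ be smooth projective curves of genus at least two. A \emph{Kodaira cover} is a normal
cyclic cover $S\to T\times C$ of $2$-power degree such that its branch locus $B$ is \'etale of degree two
over $T$, and the projection $\pi:S\to T$ has connected fibers.
\end{dfn}

The map $\pi$ is then smooth. We denote its fiber by $F$, the threefold $S\times_TS$ by $Z$, and the
diagonal of $Z$ by $\Delta$. For a Kodaira \emph{double} cover we write $\sigma$ for the covering
involution and $\eta$ for the associated local system of rank one on $(T\times C)\setminus B$. In this case
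$g(F)=2g(C)$, and the eigenspaces of $\sigma$ give a splitting
$$R^1\pi_*\CC=H^1(C,\CC)\oplus\VV .$$
The first summand is constant. The second has rank $2g(C)$ and is called the \emph{Prym system}.

\begin{lem}\label{lem-kodaira}
For any Kodaira cover the sequence $1\to\Pi_F\to\Pi_S\to\Pi_T\to1$ is exact and
$\Pi_Z=\Pi_S\times_{\Pi_T}\Pi_S$. Moreover $H^*(\Pi_S,\QQ_2)=H^*(S,\QQ_2)$ and
$H^*(\Pi_Z,\QQ_2)=H^*(Z,\QQ_2)$.
\end{lem}

\begin{proof}
Let $C^\circ$ be a fiber of $(T\times C)\setminus B\to T$, and let $F^\circ\subset F$ be its preimage.
The module $H_1(C^\circ,\FF_2)$ is an extension of the trivial module $H_1(C,\FF_2)$ by $\FF_2$. By
Lemma~\ref{lem-exact}, $\pi_1((T\times C)\setminus B)$ acts on $\Pi_{C^\circ}$ through a pro-$2$ group.
The subgroup corresponding to the cover preserves the open subgroup $\Pi_{F^\circ}$ and acts on its quotient
$H_1(F,\FF_2)$. So $\pi_1(T)$ acts on $H_1(F,\FF_2)$ through a $2$-group. Now apply Lemma~\ref{lem-exact} to
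$S\to T$ and to $Z\to S$. The last assertion follows by comparing the Hochschild-Serre and Leray spectral
sequences, using Proposition~\ref{prop-surface}\eqref{surf-good}.
\end{proof}

\subsection{The group $\Gamma$}\label{sec-group}
We recall the construction of Kodaira~\cite{Kodaira} and Atiyah~\cite{Atiyah}. Take a smooth projective curve
$C_0$ of genus $3$ and a connected \'etale double cover $C\to C_0$ with involution $\iota$. Let
$\nu:T\to C$ be the \'etale cover with group $H_1(C,\FF_2)$, and let $B\subset T\times C$ be the disjoint union
of the graphs of $\nu$ and $\iota\nu$. Since $\nu^*$ vanishes on $H^1(C,\FF_2)$, the class of $B$ is divisible
by two. So there is a Kodaira double cover $S\to T\times C$ branched along $B$. We fix one and call it the
\emph{Atiyah-Kodaira surface}. Here $g(C)=5$ and $g(F)=10$. As $B$ is also \'etale over $C$, the projection
$S\to C$ is a fiber bundle with connected fibers too.

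\begin{dfn}
For the Atiyah-Kodaira surface let $U=Z\setminus\Delta$, and let $w$ be the involution of $Z$ that exchanges
the factors. We set $V=U/w$ and $\Gamma=\pi_1(V)$.
\end{dfn}

\section{Preliminaries}\label{sec-prelim}

\subsection{Monodromy of the Atiyah-Kodaira surface}
In higher genus, much more precise results than the following were proved by Salter-Tshishiku~\cite{ST}.

\begin{prop}\label{prop-prym}
The Prym system of the Atiyah-Kodaira surface is irreducible.
\end{prop}

\begin{proof}
Fix $\tau\in T$ with image $x_0\in C_0$. Let $\varrho$ be the direct image of $\eta_\tau$ on
$\Sigma=C_0\setminus\{x_0\}$. Its holonomy lies in the group $D$ of signed permutation matrices of size two,
and equals $-1$ around $x_0$. Hence $\VV_\tau\cong H_1(\Sigma,\varrho)$, a space of dimension $10$ with a
nondegenerate intersection form. Up to sign, $\pi_1(T)$ acts on it by pushing $x_0$, through its inclusion as a
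finite index subgroup of $\pi_1(C_0)$.

The holonomy defines a map $H_1(C_0,\FF_2)\to D/\{\pm1\}=\FF_2^2$, where we take the classes of two reflections
as a basis. Its two coordinates have nonzero cup product, since the product of commutators around $x_0$ has
holonomy $-1$. By Witt's theorem there is a geometric symplectic basis $a_i,b_i$ ($i=1,2,3$) of curves in
$\Sigma$ such that $a_1,b_1$ have as holonomies two reflections that generate $D$, and the other four curves have
holonomy $\pm1$. Sliding a curve across $x_0$ changes the sign of its holonomy, and this can be done without
meeting the other curves. So we may assume that these four holonomies are trivial.

For a simple closed curve $c\subset\Sigma$, let $P_c$ be the span of the cycles $c\otimes e$, where $e$ is a flat
section of $\varrho$ along $c$. The intersection numbers show that $\VV_\tau$ is the direct sum of the lines
$P_{a_1},P_{b_1}$ and the planes $P_{a_2},P_{b_2},P_{a_3},P_{b_3}$. Put
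$$N_c(v)=\sum_e\langle v,c\otimes e\rangle\,c\otimes e,$$
where $e$ runs over an orthonormal basis of flat sections. Let $c'$ be obtained by sliding $c$ across $x_0$. The
product of the Dehn twist about $c$ and the inverse twist about $c'$ is a point push. For $k$ sufficiently
divisible its $k$-th power acts as $\pm(1+k(N_c-N_{c'}))$. Hence $N_c-N_{c'}$ lies in the algebra generated by the
monodromy. If $c$ has trivial holonomy, then $N_{c'}=0$.

By Deligne's semisimplicity theorem~\cite{Deligne}, it suffices to show that a projector $u$ commuting with the
monodromy is $0$ or $1$. For $c$ with trivial holonomy and $\dim P_c=2$, the projector preserves $P_c$, which is the
image of $N_c$. Let $u_2,u_3$ be its restrictions to $P_{a_2},P_{a_3}$. If $c$ is the band sum of $a_2$ and $a_3$
along an arc with parallel transport $h$, then $P_c$ is the graph of $\pm h$, and so $u_3h=hu_2$. The arc can be
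rerouted around $a_1$ or around $b_1$. Hence $u_2$ commutes with $D$ and is a scalar. Replacing $u$ by $1-u$ if
necessary, we have $u_2=u_3=1$.

The image $I$ of $u$ now contains $P_{a_2}$ and $P_{a_3}$. Applying $N_{b_2}$ and $N_{b_3}$, it contains $P_{b_2}$
and $P_{b_3}$. Finally let $c$ be a band sum of $a_1$ and $a_2$ along an arc that misses the other curves, and slide
it across $x_0$ away from $b_2$. At the point $c\cap b_2$, the flat section $e$ of $c$ is orthogonal to that of $c'$.
So $I$ contains $(N_c-N_{c'})(b_2\otimes e)=\pm c\otimes e$, which generates $P_{a_1}$ modulo $P_{a_2}$. The same
argument applies to $b_1$, and $u=1$.
\end{proof}

\subsection{Cohomology twisted by characters}
Let $T$ and $C$ be any smooth projective curves with $g(C)\geq2$. In this subsection $L$ and $L'$ are irreducible
complex local systems with finite monodromy on a dense Zariski open subset of $T\times C$, which we shrink freely.

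\begin{dfn}
We call $L$ \emph{moving} if it has nontrivial monodromy around some irreducible curve that dominates both $T$
and $C$. For a character $\chi$ of $\pi_1(C)$ of finite order, $\cH(L,\chi)$ is the local system on a dense open set
$T^\circ\subset T$ with stalks $H^1(C,j_*L_\tau\otimes\chi)$. Here $L_\tau$ is the restriction of $L$ to
$\{\tau\}\times C$, and $j$ is the inclusion of its domain in~$C$.
\end{dfn}

The local system $\cH(L,\chi)$ is semisimple~\cite{Deligne}, and its dual is $\cH(L^\vee,\chi^{-1})$. If $L$ is not
moving, it becomes a pullback from $C$ over a finite cover of $T^\circ$, so $\cH(L,\chi)$ has finite monodromy.

The use of generic characters of an abelian variety to obtain large monodromy appears in work of
Lawrence-Sawin~\cite{LS}. We need the following version.

\begin{prop}\label{prop-generic}
Assume that $L$ is moving. For all $\chi$ of finite order outside a proper Zariski closed subset of
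$\Hom(\pi_1(C),\CC^*)$,
$$\dim\Hom(\cH(L,\chi),\cH(L',\chi))\leq\dim\Hom(L,L').$$
In particular $\cH(L,\chi)$ is irreducible for all $\chi$ outside such a subset.
\end{prop}

\begin{proof}
Let $P$ be the intersection complex on $T\times C\times C$ of the local system with stalks
$L^\vee_{(\tau,x)}\otimes L'_{(\tau,y)}$. Consider the maps
$$T\times C\times C\xrightarrow{\ q\ }C\times C\xrightarrow{\ \delta\ }J,\qquad\delta(x,y)=y-x,$$
where $J$ is the Jacobian of $C$. We regard $\chi$ as a local system on $J$ and use the same letter for its
pullbacks. Over $T^\circ$, the complex $P[-3]$ is the fiberwise external product of the sheaves $j_*L^\vee$ and
$j_*L'$. By the K\"unneth formula and the decomposition theorem~\cite{BBD} for the projection to $T$, the space
$\Hom(\cH(L,\chi),\cH(L',\chi))$ is a direct summand of
$$H^{-1}(T\times C\times C,P\otimes\chi)=H^{-1}(C\times C,Q\otimes\chi),\qquad Q=Rq_*P.$$

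We first show that $Q$ is perverse. Write $L^x$ for the restriction of $L$ to $T\times\{x\}$, with $x$ general. Call
a puncture of this curve moving if it lies on a boundary curve that dominates both factors. The loops around the
moving punctures and their conjugates generate a normal subgroup of the monodromy group of $L$. This subgroup is
nontrivial and $L$ is irreducible, so it has no nonzero coinvariants in $L$. For general $(x,y)$ the system $L'^y$ is
unramified at the moving punctures of $L^x$. Therefore $\Hom(L^x,L'^y)=0$, and $P$ has no nonzero subobject pulled back
from $C\times C$. This says that ${}^p\cH^{-1}(Q)=0$, see \cite[4.2.6]{BBD}. By the relative hard Lefschetz theorem and
the decomposition theorem, $Q$ is a semisimple perverse sheaf.

Write $Q=Q_1\oplus Q_2$, where $Q_1$ is the sum of the simple summands whose support is exactly the diagonal $\Delta_C$.
The map $\delta$ contracts $\Delta_C$ to $0$ and is finite over $J\setminus\{0\}$. On $\Delta_C$, the cohomology sheaves
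of $Q_2$ in degrees $-1$ and $0$ have finite support. Thus $H^i(\Delta_C,Q_2)=0$ for $i>0$. The same holds for the dual
of $Q_2$, so $R\delta_*Q_2$ is perverse. The generic vanishing theorem of Kr\"amer-Weissauer~\cite[Thm.~1.1]{KW} says
that a perverse sheaf on a complex abelian variety, twisted by a character outside a proper closed subset, has
cohomology only in degree zero. For such $\chi$ we get $H^{-1}(C\times C,Q_2\otimes\chi)=0$.

It remains to consider $Q_1$, on whose support $\chi$ is trivial. The space $H^{-1}(Q_1)$ embeds in the space of sections
of $\cH^{-1}(Q)$ over a dense open subset of $\Delta_C$. For general $x$ the complex $P[-3]$ is a sheaf near
$T\times\{(x,x)\}$. We saw this over $T^\circ$, and at the remaining points the boundary divisor is smooth. Hence
$$\cH^{-1}(Q)_{(x,x)}=H^2\bigl(T\times\{(x,x)\},P[-3]\bigr)\cong\Hom(L^x,L'^x).$$
As $x$ varies, these spaces form a local system whose sections are $\Hom(L,L')$.
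\end{proof}

\subsection{Pencils}
The next lemma is a variant of the Siu-Beauville theorem. Compare \cite{Cat03} for discrete groups and
\cite{vDdB} for pro-$\ell$ groups.

\begin{lem}\label{lem-pencil}
Let $Y$ be a smooth projective surface, $T$ a smooth projective curve of genus $g\geq2$, and $\rho:\Pi_Y\to\Pi_T$ a
surjection with finitely generated kernel. Then there is a morphism $f:Y\to T'$ with connected fibers onto a curve of
genus $g$ such that $\ker f_*=\ker\rho$. The fundamental group of a general fiber of $f$ has dense image in this kernel.
\end{lem}

\begin{proof}
Embed $\QQ_2$ in $\CC$. A Lagrangian subspace of $H^1(\Pi_T,\QQ_2)$ gives a $g$-dimensional subspace of $H^1(Y,\CC)$ on
which the cup product vanishes. By Catanese's isotropic subspace theorem~\cite[Thm.~1.10]{Cat91}, it is the pullback of
an isotropic subspace under a morphism $f:Y\to T'$ with connected fibers onto a curve. In particular $g(T')\geq g$.
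The subgroup $f_*(\ker\rho)\subset\Pi_{T'}$ is finitely generated and normal. It is not open, since a nonzero class in
$H^1(T',\CC)$ vanishes on it. So it is trivial, and $f_*$ factors through a surjection $\Pi_T\to\Pi_{T'}$. Hence
$g(T')=g$, and this surjection is an isomorphism.

The quotient of $\pi_1(Y)$ by the image of the group of a general fiber is the orbifold group of $T'$, with orders given
by the multiplicities of the fibers~\cite{Cat03}. So it suffices to show that all multiplicities are odd. Suppose one
is even. Take an open subgroup of $\Pi_{T'}$ of index $n$ and genus $g_n$, with preimage $H\subset\Pi_Y$. The orbifold
group gives $\dim H^1(H,\FF_2)\geq2g_n+n-1$. If $\ker\rho$ has $r$ generators, then $\dim H^1(H,\FF_2)\leq2g_n+r$.
This is absurd for large~$n$.
\end{proof}

\section{Kodaira covers in characteristic zero}\label{sec-zero}

\subsection{A coincidence theorem}
We use the following case of the holomorphic Lefschetz formula for correspondences (cf.~\cite{Stern}).

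\begin{lem}\label{lem-lefschetz}
Let $s,t:Y\to M$ be morphisms of smooth projective varieties of the same dimension $n$, with $s(y)\neq t(y)$ for all $y$.
Then
$$\sum_q(-1)^q\tr\bigl(s_*t^*\mid H^{0,q}(M)\bigr)=0.$$
\end{lem}

\begin{proof}
The bundle $\mathrm{pr}_1^*\Omega^n_M$ is a holomorphic direct summand of $\Omega^n_{M\times M}$. The corresponding
component of the current of integration over the diagonal is $\bar\partial$-closed and supported on the diagonal. Its
Dolbeault class therefore vanishes on the complement of the diagonal, and pulls back to zero under $(s,t)$. This class is
the part of the K\"unneth decomposition of the diagonal that lies in $\bigoplus_qH^{n,n-q}(M)\otimes H^{0,q}(M)$. As in the
usual Lefschetz formula, the integral of its pullback over $Y$ is the alternating sum in the statement.
\end{proof}

\begin{thm}\label{thm-coincidence}
Let $S\to T\times C$ be a Kodaira double cover with irreducible Prym system. Let $Y$ be a smooth projective surface, and let
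$s,t:Y\to S$ be surjective morphisms such that $f=\pi s=\pi t$ has connected fibers. Denote by $a,b:Y\to C$ the composites
of $s,t$ with the projection to $C$. If $(a,b):Y\to C\times C$ is surjective, then $s(y)=t(y)$ for some~$y\in Y$.
\end{thm}

\begin{proof}
Suppose that $s$ and $t$ never agree. The operator $\Theta=s_*t^*$ comes from an endomorphism of $R\pi_*\CC$, so it acts on
the Leray spectral sequence of $\pi$. It acts on $R^0\pi_*\CC$ as $d=\deg s$. Since $\VV$ is irreducible of rank greater than
one, it acts on $R^1\pi_*\CC$ as $\Theta_C\oplus\mu$, where $\Theta_C$ is an endomorphism of $H^1(C,\CC)$ and $\mu$ is a scalar.
Put $g=g(C)$ and $\gamma=g(T)$. We show that $\mu=0$, and then that $\mu\neq0$.

Let $\theta$ be the trace of $\Theta_C$ on $H^{0,1}(C)$. Lemma~\ref{lem-lefschetz} on a general fiber of $f$ gives
\begin{equation}\label{eq-fiber}
d-\theta-g\mu=0.
\end{equation}
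The $\sigma$-invariant part of $H^{0,*}(S)$ is $H^{0,*}(T)\otimes H^{0,*}(C)$. The anti-invariant part is the $(0,2)$-part of
$H^1(T,\VV)$, of dimension $h=\chi(\cO_S)-\chi(\cO_{T\times C})$. So Lemma~\ref{lem-lefschetz} on $Y$ gives
\begin{equation}\label{eq-total}
(1-\gamma)(d-\theta)+h\mu=0.
\end{equation}
Let $K_C$ denote the pullback to $T\times C$ of the canonical class of $C$. Since $B$ is \'etale over $T$, adjunction gives
$B^2=-K_C\cdot B$. The Riemann-Roch theorem for the square root of $\cO(-B)$ that defines $S$ then yields
$h=g(\gamma-1)+\frac18K_C\cdot B$. Combining this with \eqref{eq-fiber} and \eqref{eq-total},
$$\mu\,(K_C\cdot B)=0.$$
If $K_C\cdot B$ were zero, the branch points would be constant and $\VV$ would have scalar monodromy. Hence $\mu=0$.

Now choose an irreducible curve $\Xi\subset Y$ that $(a,b)$ maps onto the diagonal of $C\times C$. On $\Xi$ we have $t=\sigma s$.
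If $\Xi$ lay in a fiber of $f$, then $s(\Xi)$ would be a whole fiber of $\pi$. It would contain a fixed point of $\sigma$, and
$s$ and $t$ would agree somewhere. So $\Xi$ meets the general fiber $D$ of $f$. The maps $s$ and $\sigma t$ are distinct on $D$,
because $a\neq b$. Thus their coincidence number on $D$ is positive, while that of $s$ and $t$ is zero. By the topological
Lefschetz formula these two numbers are
$$\deg s+\deg t-\tr\Theta_C+2g\mu\quad\text{and}\quad\deg s+\deg t-\tr\Theta_C-2g\mu.$$
Hence $\mu\neq0$, a contradiction.
\end{proof}

\subsection{Recovering a Kodaira cover from its group}

\begin{thm}\label{thm-recover}
Let $S\to T\times C$ be the Atiyah-Kodaira surface, $Y$ a smooth projective surface, and $\rho:\Pi_Y\to\Pi_S$ a surjection with
finitely generated kernel. Then there are a Kodaira double cover $S'\to T'\times C'$, a surjective morphism $s:Y\to S'$, and an
isomorphism $\alpha:\Pi_S\to\Pi_{S'}$ with $s_*=\alpha\rho$.

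Moreover, the induced maps $f:Y\to T'$ and $a:Y\to C'$ have connected fibers, $\alpha$ descends to isomorphisms
$\Pi_T\cong\Pi_{T'}$ and $\Pi_C\cong\Pi_{C'}$, and the Prym system of $S'$ is irreducible.
\end{thm}

\begin{proof}
The maps from $\Pi_S$ to $\Pi_T$ and $\Pi_C$ are surjective with finitely generated kernels. Lemma~\ref{lem-pencil} gives
$f:Y\to T'$ and $a:Y\to C'$, and we identify $\Pi_{T'}=\Pi_T$ and $\Pi_{C'}=\Pi_C$. Since $\ker f_*\neq\ker a_*$, the two pencils
are different and $(f,a):Y\to T'\times C'$ is surjective.

Fix a field isomorphism $\overline{\QQ}_2\cong\CC$, and use it to identify the two fields of coefficients. Over a dense open set,
$(f,a)_*\CC$ is a sum of irreducible local systems $L_i$. Their monodromy groups are finite, say of exponent dividing $e$. The set
of the $L_i$ is stable under duality and under Galois conjugation.

\smallskip\noindent\emph{Step 1: choice of a character.}
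Let $\chi$ be a character of finite order of $\Pi_C$. The group $\Pi_T$ acts continuously on
$$H^1(\Pi_F,\chi)=H^1(F,\chi)=H^1(C,\chi)\oplus W_\chi,$$
where $W_\chi$ is the stalk of $\cH(\eta,\chi)$ and has dimension $10$. Through $\pi_1(T')\to\Pi_T$ we regard $W_\chi$ as a local
system on \emph{all} of $T'$. Let $D$ be a general fiber of $f$. By Lemma~\ref{lem-pencil}, $\rho$ maps $\pi_1(D)$ onto a dense
subgroup of $\Pi_F$. So $H^1(\Pi_F,\chi)\to H^1(D,a^*\chi)$ is injective. It is compatible with monodromy, and over a dense open
subset of $T'$ we obtain
\begin{equation}\label{eq-embed}
W_\chi\hookrightarrow R^1f_*(a^*\chi)=\bigoplus_i\cH(L_i,\chi).
\end{equation}

For $N$ a power of two, $\Pi_C$ has $N^{10}$ characters of order dividing $N$. They are the $N$-torsion points of the character
torus of $C$, and also of that of $C'$. A proper closed subset of either torus contains $O(N^9)$ of them. We can therefore fix
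$\chi$ with $\chi^e\neq1$ such that Proposition~\ref{prop-generic} holds for both $\chi$ and $\chi^{-1}$, for the pair
$(\eta,\eta)$ on $T\times C$ and for all pairs $(L_i,L_j)$ on $T'\times C'$ with $L_i$ moving.

Then $W_\chi$ is an irreducible representation of $\pi_1(T)$. It has infinite image. Indeed, on $T$ it underlies a complex
variation of Hodge structure with $h^{1,0}=h^{0,1}=5$. If the monodromy were finite, the theorem of the fixed part~\cite{Deligne}
would make the Hodge decomposition flat, against irreducibility. Both properties pass to $\Pi_T$, and from there to the dense
subgroup~$\pi_1(T')$.

\smallskip\noindent\emph{Step 2: a cyclic cover.}
By \eqref{eq-embed}, $W_\chi$ embeds in $\cH(L,\chi)$ for some $L=L_i$. This $L$ is moving, since the monodromy is infinite. Hence
$W_\chi\cong\cH(L,\chi)$ by irreducibility. As $\chi^e\neq1$, the sheaf $j_*L_\tau\otimes\chi$ has no cohomology in degrees $0$ and $2$.
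Its Euler characteristic on the curve $C'$ of genus $5$ gives
$$10=8\rank L+\sum_{x\in C'}\codim L_\tau^{I_x},$$
where $I_x$ is the local monodromy group at $x$. So $L$ has rank one, and $L_\tau$ is ramified at exactly two points.

Choose $\kappa\in\mathrm{Gal}(\overline{\QQ}_2/\QQ_2)$ that inverts the roots of unity of $2$-power order and fixes those of odd order.
Since $\eta$ is rational and self-dual, the continuous representations $\kappa(W_\chi)$ and $W_\chi^\vee$ of $\Pi_T$ are both isomorphic
to $W_{\chi^{-1}}$. Hence $\cH(\kappa L,\chi^{-1})\cong\cH(L^\vee,\chi^{-1})$, and Proposition~\ref{prop-generic} gives
$\kappa L\cong L^\vee$. This means that the order $m$ of $L$ is a power of two.

Let $S'\to T'\times C'$ be the normal cyclic cover of degree $m$ defined by $L$. The pullback of $L$ to $Y$ is trivial and $Y$ is
normal, so $(f,a)$ lifts to a surjective morphism $s:Y\to S'$. In particular $S'\to T'$ has connected fibers.

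\smallskip\noindent\emph{Step 3: $S'$ is a Kodaira cover.}
The branch locus consists of a curve $B'$, finite of degree two over $T'$, and possibly some fibers $\{\tau_0\}\times C'$. We use the
fact that $\cH(L,\chi)\cong W_\chi$ has trivial local monodromy at every $\tau_0\in T'$.

Suppose that $B'$ has a single point over $\tau_0$. Take a small disc $O\subset C'$ around that point, with boundary $c$, and take
$\tau$ close to $\tau_0$. Put $M=L_\tau\otimes\chi$. Its monodromies at the two points of $B'_\tau\subset O$ are nontrivial and inverse
to each other. So the stalk of $\cH(L,\chi)$ is $H_1(C'\setminus B'_\tau,M)$, and $c$ carries a twisted cycle $[c]_M$. This cycle is
nonzero in $H_1(O\setminus B'_\tau,M)$, as one sees by retracting onto a wedge of two circles. It stays nonzero in
$H_1(C'\setminus B'_\tau,M)$, because
$$H_2(C'\setminus O,c\,;M)\cong H^0(C'\setminus O,M)=0.$$
The last equality holds since $M^e=\chi^e\neq1$. Likewise $[c]_{M^\vee}\neq0$. A suitable power of a small loop around $\tau_0$ acts as
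the $k$-th power of the Dehn twist about $c$, with $k>0$. That is, it acts by
$$v\mapsto v\pm k\langle v,[c]_{M^\vee}\rangle[c]_M.$$
The intersection pairing is perfect, so this map is not the identity. This contradiction shows that $B'$ is \'etale over $T'$.
If $L$ were ramified along $\{\tau_0\}\times C'$, the local monodromy of $\cH(L,\chi)$ at $\tau_0$ would now be a scalar different from
$1$. So $S'$ is a Kodaira cover. Denote its fiber by~$F'$.

\smallskip\noindent\emph{Step 4: the isomorphism.}
By Lemmas~\ref{lem-pencil} and~\ref{lem-kodaira}, $H=s_*(\ker f_*)$ is an open subgroup of $\Pi_{F'}$. It has open image in $\Pi_{C'}$.
Its subgroup $s_*(\ker\rho)$ is finitely generated and normal, and has trivial image in $\Pi_{C'}$. By
Proposition~\ref{prop-surface}\eqref{surf-normal} this subgroup is trivial. Hence $s_*=\alpha\rho$ for a homomorphism
$\alpha:\Pi_S\to\Pi_{S'}$ over $\Pi_T$ and over $\Pi_C$, with $\alpha(\Pi_F)=H$.

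If $H$ has genus $g_H$, then
$$18=2g(F)-2\geq2g_H-2\geq2g(F')-2>8m.$$
Thus $m=2$, $g(F')=10$, and $H=\Pi_{F'}$. The surjection $\Pi_F\to\Pi_{F'}$ is then an isomorphism, and so is $\alpha$. Finally,
$\alpha$ identifies the $\Pi_T$-modules $H^1(F')/H^1(C')$ and $H^1(F)/H^1(C)$. By Proposition~\ref{prop-prym} and the density of
$\pi_1(T')$ in $\Pi_T$, the Prym system of $S'$ is irreducible.
\end{proof}

\section{Proofs of the main theorems}\label{sec-proofs}

\subsection{Proof of Theorem~\ref{thm-main}\eqref{main-p}}\label{sec-realize}
Let $p$ be odd, $k=\Fpbar$ and $R=W(k)$, and fix an embedding $R\subset\CC$. We use the specialization theorem in the following form
\cite[XIII, 2.9 and 2.10]{SGA1}. Consider the complement of a relative normal crossings divisor in a smooth projective $R$-scheme with
connected fibers. This complement, its special fiber, and its complex fiber have the same prime-to-$p$ fundamental group.

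Choose a smooth projective curve of genus $3$ over $R$, and an orientation-preserving homeomorphism of its complex fiber with $C_0$.
Transport the covers $C\to C_0$ and $T\to C$, and the double cover of $(T\times C)\setminus B$, along this homeomorphism. Each is Galois
of $2$-power degree, so they extend one after another over $R$. By Abhyankar's lemma the last one extends to a double cover
$S\to T\times C$ branched along $B$, with $S\to T$ smooth. We keep the same letters for these $R$-schemes.

Let $\overline V=Z/w$, and let $E\cong S$ be the image of $\Delta$. Both are smooth and projective over $R$. The complex fiber of
$V=\overline V\setminus E$ is homeomorphic to the threefold of \S\ref{sec-group}. Hence
\begin{equation}\label{eq-special}
\pi_1(V_k)^{(p')}\cong\Gamma^{(p')}.
\end{equation}

We now contract $E$, following Keel~\cite{Keel} and Zaal~\cite{Zaal}. We include the argument because we need it over $R_n=R/p^n$.
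The bundle $\omega=\omega_{S/T}$ is ample. Indeed, $\omega^2$ is the pullback of $2K_C+B$, which has degree $K_C\cdot B_i>0$ on each
component $B_i$ of $B$. It has positive degree on every other curve and positive square, so the Nakai-Moishezon criterion applies.

Let $\cM$ be the norm of $\mathrm{pr}_1^*\omega$ under $Z\to\overline V$. Its pullback to $Z$ is
$\mathrm{pr}_1^*\omega\otimes\mathrm{pr}_2^*\omega$, so $\cM$ is ample. Since $E$ pulls back to $2\Delta$, we have $\cM|_E=\omega^2$ and
$\cO(E)|_E=\omega^{-2}$. Thus
$$\cL=\cM(E)$$
is trivial on $E$, and therefore nef. By Fujita's vanishing theorem~\cite{Fujita} there is $r\geq1$ such that
$\cL^m(-rE)=\cM^r\otimes\cL^{m-r}$ has no $H^1$ on $\overline V_k$ for all $m\geq r$. By induction on $n$ the same holds on
$\overline V_{R_n}$. So every section of $\cL^m$ on $(rE)_{R_n}$ extends to $\overline V_{R_n}$.

The scheme $(rE)_{R_n}$ is a nilpotent thickening of $E_k$. The kernel of $\Pic((rE)_{R_n})\to\Pic(E_k)$ has a finite filtration by
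subquotients of $k$-vector spaces, so it is killed by a power of $p$. Hence, if $m$ is a large power of $p$, then $\cL^m$ has a section
$z_0$ on $\overline V_{R_n}$ without zeros on $E$. We may also assume that $\cM^m$ is very ample. Choose sections that embed
$\overline V_{R_n}$, and let $z_1,\dots,z_N$ be their images under $\cM^m\to\cL^m$. Then $[z_0:\dots:z_N]$ is a morphism to $\PP^N$.
It sends $E$ to the point $o=[1:0:\dots:0]$, and embeds $V_{R_n}$ as a closed subscheme of $\PP^N\setminus\{o\}$.

Let $X_p$ be the intersection of $V_k$ with a general hyperplane. The hyperplane misses $o$, so $X_p$ is projective, and it is smooth by
Bertini's theorem. Any lift of the hyperplane gives a smooth projective lift of $X_p$ to~$R_n$.

The normalization $\widehat V$ of the closure of $V_k$ in $\PP^N_k$ is the union of $V_k$ and a finite set. The surface $X_p$ is an ample
Cartier divisor contained in the smooth locus of this normal projective threefold. By Grothendieck's Lefschetz theorem
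\cite[XII, 3.4 and 3.5]{SGA2}, $X_p$ is connected, and $\pi_1(X_p)$ is the inverse limit of the fundamental groups of its Zariski open
neighborhoods in $\widehat V$. Each neighborhood has finite complement. By purity of the branch locus, those contained in $V_k$ have the
same fundamental group as $V_k$. So $\pi_1(X_p)\cong\pi_1(V_k)$, and \eqref{eq-special} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm-main}\eqref{main-0}}
Suppose that $\Pi_{Y_0}\to\Gamma^{(2)}=\Pi_V$ is a surjection with finitely generated kernel, where $Y_0$ is smooth and projective. We may
assume that the base field is $\CC$. Multiplying by $\PP^2$ and taking hyperplane sections, we may also assume that $Y_0$ is a surface.

The subgroup $\Pi_U\subset\Pi_V$ has index two. Let $Y\to Y_0$ be the corresponding \'etale double cover, with involution $\varepsilon$.
We get a surjection $\rho:\Pi_Y\to\Pi_U$ with finitely generated kernel, and $\rho\varepsilon_*=w_*\rho$ up to conjugation. Let
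$p_1,p_2:\Pi_U\to\Pi_S$ be induced by the two projections, which are fiber bundles with fiber a punctured curve. In particular $p_1$ is
surjective with finitely generated kernel.

Apply Theorem~\ref{thm-recover} to $p_1\rho$. It gives $s:Y\to S'$, the maps $f$ and $a$, and the isomorphism $\alpha$. Put
$t=s\varepsilon$ and $b=a\varepsilon$. Then
\begin{equation}\label{eq-st}
s_*=\alpha p_1\rho,\qquad t_*=\alpha p_2\rho\quad\text{up to conjugation}.
\end{equation}
It follows that $f$ and $f\varepsilon$ induce the same map on $H^1(T')$. As $g(T')\geq2$, they are equal, and we obtain a morphism
$$(s,t):Y\to Z'=S'\times_{T'}S'.$$
The map $U\to C\times C$ is dominant, so the two copies of $H^1(C)$ in $H^1(U)$ are different. By \eqref{eq-st} we get
$a^*H^1(C')\neq b^*H^1(C')$. Since $a$ and $b$ have connected fibers, $(a,b):Y\to C'\times C'$ is surjective. In particular $s\neq t$. By
Theorem~\ref{thm-coincidence}, the pullback of the diagonal $\Delta'\subset Z'$ is a nonzero effective divisor on $Y$. Hence
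\begin{equation}\label{eq-nonzero}
(s,t)^*[\Delta']\neq0\quad\text{in }H^2(Y,\QQ_2).
\end{equation}

We now compute this class from the groups. By Lemma~\ref{lem-kodaira}, $\alpha\times\alpha$ is an isomorphism $\Pi_Z\to\Pi_{Z'}$. Compare
$(s,t)_*$ with the composite
\begin{equation}\label{eq-composite}
\Pi_Y\xrightarrow{\ \rho\ }\Pi_U\longrightarrow\Pi_Z\xrightarrow{\ \alpha\times\alpha\ }\Pi_{Z'}.
\end{equation}
By \eqref{eq-st} their first components agree, and their second components differ by conjugation by some $x\in\Pi_{S'}$. The image of $x$ in
$\Pi_{T'}$ is central, hence trivial. So the two maps are conjugate by $(1,x)\in\Pi_{Z'}$, and they agree on cohomology.

By Poincar\'e duality, $[\Delta]$ is determined up to a nonzero scalar by the homomorphism of graded rings $H^*(Z,\QQ_2)\to H^*(S,\QQ_2)$ given
by restriction to the diagonal. By Lemma~\ref{lem-kodaira}, this homomorphism is induced by the diagonal map $\Pi_S\to\Pi_Z$. The same holds
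for $S'$, and $\alpha\times\alpha$ commutes with the diagonal maps. Thus $(\alpha\times\alpha)^*[\Delta']$ is a multiple of
$[\Delta]\in H^2(\Pi_Z,\QQ_2)$.

The class $[\Delta]$ vanishes in $H^2(U,\QQ_2)$. The map $H^2(\Pi_U,\ZZ/2^n)\to H^2(U,\ZZ/2^n)$ is injective, because a central extension of
$\Pi_U$ by $\ZZ/2^n$ is a pro-$2$ group, and so splits as soon as it splits over $\pi_1(U)$. Therefore $[\Delta]$ vanishes in
$H^2(\Pi_U,\QQ_2)$. By \eqref{eq-composite} we get $(s,t)^*[\Delta']=0$, which contradicts \eqref{eq-nonzero}.\qed

\subsection{Proof of Theorem~\ref{thm-all}}
By Serre~\cite{Serre-top}, every finite group acts freely on some simply connected smooth projective variety over $\Fpbar$. For $p$ odd, let
$P$ be such a variety for $\ZZ/2$. Let $\ZZ/2$ act on $X_p\times X_p\times P$, exchanging the first two factors. The quotient has fundamental
group $(\pi_1(X_p)\times\pi_1(X_p))\rtimes\ZZ/2$, whose prime-to-$p$ quotient is $\Lambda^{(p')}$.

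For $p=2$, a homomorphism from $\Lambda$ to a group of odd order kills $\ZZ/2$. It therefore identifies the two commuting copies of $\Gamma$,
and $\Lambda^{(2')}=H_1(V,\ZZ)^{(2')}$. The rank of $H_1(V,\ZZ)$ is $b_1(\overline V)$, because the class of $E$ is nonzero, so this rank is
even. Thus $\Lambda^{(2')}$ is realized by the product of an abelian variety and a variety with finite fundamental group. In all cases
hyperplane sections reduce the dimension to two.

If $\Pi_Y\cong\Lambda^{(2)}$ in characteristic zero, then a double cover of $Y$ has pro-$2$ fundamental group
$\Gamma^{(2)}\times\Gamma^{(2)}$. The projection to one factor contradicts Theorem~\ref{thm-main}\eqref{main-0}.\qed

\section{An example}\label{sec-example}
Nicol\'as~\cite[Question~1]{Nicolas} asked whether a nonabelian free group can be a normal subgroup of a K\"ahler group. We do not settle
this over $\CC$, but our surfaces answer its pro-$2$ analogue in every odd characteristic.

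Let $\widetilde X_p\subset U_k$ be the \'etale double cover of $X_p$. Its pro-$2$ fundamental group is $\Pi_U$. The bundle $U\to S$ has fiber
$F\setminus\{\mathrm{pt}\}$, whose first homology is that of $F$. By Lemma~\ref{lem-exact} and the proof of Lemma~\ref{lem-kodaira} there is an
exact sequence
$$1\to\Pi_{F\setminus\{\mathrm{pt}\}}\to\Pi_{\widetilde X_p}\to\Pi_S\to1.$$
So the pro-$2$ fundamental group of the smooth projective surface $\widetilde X_p$ has a normal subgroup that is free pro-$2$ of rank~$20$.

The two projections $\widetilde X_p\to S_k$ have no coincidences, and it is instructive to compare them with Theorem~\ref{thm-coincidence}. The
class of $\widetilde X_p$ in $Z_k$ is $m(\mathrm{pr}_1^*\omega+\mathrm{pr}_2^*\omega+2\Delta)$, so it acts on the Prym system by $\mu=2m$. Over
$\CC$, the holomorphic Lefschetz formula forces $\mu\,(K_C\cdot B)=0$. In \S\ref{sec-realize} the integer $m$ was a power of $p$, so the same
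equation holds in~$k$ although $\mu\neq0$ in~$\ZZ$.

\end{document}
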